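\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\NN{\mathbb N}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\PP{\mathbb P}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\cU{\mathcal U}
\def\cB{\mathcal B}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\let\epsilon\varepsilon
\let\phi\varphi

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Linear Growth of Unbounded Degree Sequences in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a normal projective variety of dimension $d$ over an algebraically closed field $k$, with a very ample divisor $H$. Suppose that $f$ is a dominant rational self-map of $X$. Its degree is $\deg(f)=(f^*H\cdot H^{d-1})$. On $\PP^d$, with $H$ a hyperplane, this is the degree of the coprime forms which define $f$. Following Urech \cite{U}, the degree sequence of $f$ is
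$$
D_f(n)=\max\{\deg(f^j)\mid 0\le j\le n\}.
$$
For birational maps of surfaces the possible rates of growth are known: the degrees are bounded, or they grow linearly, quadratically or exponentially (Diller and Favre \cite{DF}). In higher dimension, Hu \cite{H} has recently obtained exponential-polynomial upper bounds. Much less is known about how slowly an unbounded degree sequence can grow.

Urech asks (Question 2 of \cite{U}) whether a rate such as $\sqrt n$ can occur, or whether unbounded degree sequences grow at least linearly. The rate $\sqrt n$ would also contradict Conjecture 2 of Silverman \cite{S}. As far as we know, the best general lower bounds for an unbounded $D_f$ are the following.
\begin{enumerate}
\item[1.] If $f$ is an automorphism of an affine variety, then $D_f(n)\ge cn^{1/d}$ for some $c>0$ (\cite{U} for affine space, Cantat and Xie \cite{CX} in general).
\item[2.] If $f$ is a birational map of $\PP^d$, then $D_f$ is bounded below by an explicit function which tends to infinity, though far more slowly than any iterated logarithm (Theorem C of \cite{CX}).
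\end{enumerate}
Lonjou and Urech \cite{LU} obtain linear growth for those birational maps of $\PP^d$ which are not conjugate to a pseudo-automorphism of any variety. This hypothesis excludes all polynomial automorphisms.

In this paper we answer Urech's question in characteristic zero, in every dimension. We show in Theorem \ref{Main} that {\it if $k$ has characteristic zero and $D_f$ is unbounded, then there is $c>0$ such that}
$$
D_f(n)\ge cn\quad\mbox{\it for all }n.
$$
The rate is the best possible, even for polynomial automorphisms (Example \ref{Ex}). In arbitrary characteristic, Theorem \ref{Root} gives $D_f(n)\ge cn^{1/d}$ on a class of varieties which includes $\PP^d$. These are bounds on the maximum $D_f(n)$, as are 1 and 2 above. We do not prove them for each individual degree $\deg(f^n)$.

Our starting point is the count which Cutkosky, Dalili and Kashcheyeva use to bound the growth of a value semigroup (Theorem 2.1 of \cite{CDK}). Each value gives a strict step in a chain of ideals, and the chain lies in a module whose length is a Hilbert function. We read this count in the other direction. The iterates of $f$ give a chain of linear systems $W_0\subset W_1\subset\cdots$ in which $W_n$ has degree $O(D_f(n))$, so that $n$ strict steps force $D_f(n)$ to be large. For polynomial maps such a chain is at hand, and this is Urech's proof of 1. In Section \ref{Bound} we construct the chain for birational maps of slow growth.

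It is shown in \cite{CDK} that the Hilbert function overestimates the number of values. Here it overestimates by enough to lose the correct exponent. In Section \ref{Sharper} we therefore replace the dimension of a linear system by an invariant which takes only $O(t)$ values on systems of degree at most $t$. If a value is repeated along the chain, then $f$ preserves a fibration or a finite dimensional anticanonical system. The count of values rests on the minimal model program \cite{BCHM} and on Birkar's boundedness of Fano varieties \cite{B2}. The main theorem is proven in Section \ref{Growth}, and the last section records what remains open.

\section{Notation}\label{Not}

All fields are finitely generated over the algebraically closed field $k$, unless they are algebraic closures. The letter $C$ denotes a positive constant which may change from line to line, but does not depend on $n$ or $j$.

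Suppose that $F\subset L$ has transcendence degree $e\ge1$. A {\it model} of $L/F$ is a normal projective $F$-variety $Z$ with function field $L$. We identify a prime divisor $E$ with its valuation $\nu_E$, and write $\cD(Z)$ for the set of prime divisors on $Z$. Two such sets differ in finitely many elements. Having chosen an ample Cartier divisor $H$, we put $\deg\Gamma=(\Gamma\cdot H^{e-1})$ for a Weil divisor $\Gamma$.

Let $W\subset L$ be a finite set or a finite dimensional $F$-subspace, containing a nonzero element. We define
$$
\nu_E(W)=\min_{w\in W}\nu_E(w),\qquad
M_Z(W)=-\sum_{E\in\cD(Z)}\nu_E(W)E,\qquad
h_{L/F}(W)=\deg M_Z(W).
$$
We set $h_{L/F}=0$ if $e=0$, and omit the subscript when it is clear. The divisor $M_Z(W)$ is linearly equivalent to an effective divisor, and $h(uW)=h(W)$ for $u\in L^*$. With $h(a)=h(\{1,a\})$, we have
\begin{equation}\label{eq1}
\begin{gathered}
h(a\pm b)\le h(a)+h(b),\qquad h(ab^{\pm1})\le h(a)+h(b),\\
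\max_i h(a_i)\le h(\{1,a_1,\ldots,a_r\})\le\sum_i h(a_i).
\end{gathered}
\end{equation}
If $a$ is a root of a monic polynomial with coefficients $a_i$, then $h(a)\le\sum h(a_i)$. The next lemma is standard (compare \cite{D}).

\begin{Lemma}\label{Heights}
Up to multiplicative constants, $h_{L/F}$ is independent of $Z$ and $H$. If $F\subset L'\subset L$, then $h_{L/L'}\le Ch_{L/F}$, and on subsets of $L'$ the functions $h_{L'/F}$ and $h_{L/F}$ agree up to multiplicative constants.
\end{Lemma}

\begin{proof}
On a model dominating $Z$ where $W$ has no base points, $h(W)=(M\cdot H^{e-1})$ with $M$ nef. Given a second pair $(Z',H')$, there is $c$ such that $cH-H'$ is linearly equivalent to an effective divisor on a common model. Replacing one factor at a time gives $(M\cdot H'^{e-1})\le c^{e-1}(M\cdot H^{e-1})$.

Let $Y$ be a model of $L'/F$, and let $s$ be the transcendence degree of $L/L'$. We may take $Z$ to be finite over $Y\times\PP^s$, and $H=A+B$, where $A$ and $B$ are pulled back from ample divisors on the two factors. All terms in the expansion of $(M\cdot(A+B)^{e-1})$ are nonnegative. The term $(M\cdot A^{e-s}\cdot B^{s-1})$ is a fixed positive multiple of $h_{L/L'}(W)$. If $W\subset L'$, only the term $(M\cdot A^{e-s-1}\cdot B^s)$ survives, and it is a fixed positive multiple of $h_{L'/F}(W)$.
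\end{proof}

Now let $\sigma$ be a $k$-automorphism of $L$. A subfield $F$ is {\it stable} if $\sigma F=F$. In this case $\sigma$ acts on the models, the differential forms and the prime divisors of $L/F$, with $\nu_{\sigma E}(\sigma a)=\nu_E(a)$.

A nondecreasing function $D:\NN\to[1,\infty)$ is a {\it bound} for $\sigma$ if $h_{L/k}(\sigma^na)=O(D(n))$ for every $a\in L$. We say that $\sigma$ is {\it slow} if it has a bound with $\liminf D(n)/n=0$, and $D$ then denotes such a bound. For $F$ stable, $Z$ a model of $L/F$, and fixed $W$ and $E$, we have
\begin{equation}\label{eq2}
h_{L/F}(\sigma^nW)\le CD(n),\qquad\mbox{and}\qquad
\deg\sigma^nE\le CD(n)\ \mbox{ if }\sigma^nE\in\cD(Z).
\end{equation}
The first inequality follows from (\ref{eq1}) and Lemma \ref{Heights}. For the second, apply the first to a function with a pole along $E$.

An element $a\in L$ is {\it bounded} if $\sup_{n\ge0}h_{L/k}(\sigma^na)<\infty$. By the above inequalities, the bounded elements form a stable subfield which is algebraically closed in $L$. By Lemma \ref{Heights}, bounds and boundedness are unaffected by restriction to a stable subfield. The lemma also gives $h(\sigma a)\le Ch(a)$, so $\sigma$ and $\sigma^l$ have the same bounded elements for $l\ge1$. When we replace $\sigma$ by $\sigma^l$, we replace $D(n)$ by $D(ln)$. This preserves any condition $\liminf D(n)/n^{\alpha}=0$.

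If $f$ is birational, $L=k(X)$ and $\sigma=f^*$, then $\deg(f^n)=h(\sigma^nH^0(X,H))$. Thus $D_f$ is a bound for $\sigma$, and $D_f$ is bounded if and only if all elements of $L$ are bounded.

We use two further facts. The first is Weil's regularization theorem (see \cite{Y} for arbitrary characteristic): {\it if $F$ is a stable field of bounded elements, then $\sigma$ acts as an automorphism on some model $Y$ of $F/k$.} The second is elementary.

\begin{Lemma}\label{Matrix}
Let $T$ be an automorphism of a finitely generated abelian group $G$. If $\liminf\|T^n\|/n=0$ on $G\otimes\RR$, then $T$ has finite order.
\end{Lemma}

\begin{proof}
The eigenvalues have absolute value at most 1, so they are roots of unity by Kronecker's theorem. A nontrivial Jordan block would give $\|T^n\|\ge cn$. Thus a power of $T$ is the identity modulo torsion, and there are only finitely many such automorphisms.
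\end{proof}

\section{Bounds for growth of degree sequences}\label{Bound}

The characteristic is arbitrary in this section. We first treat maps which are projective linear over a base of bounded growth. The chain of lattices in the proof is borrowed from the study of differential equations by G\'erard and Levelt \cite{GL}.

\begin{Lemma}\label{Linear}
Suppose that $\sigma$ is slow, that $F$ is a stable field of bounded elements, and that $L/F$ is a regular extension. Let $W\subset L$ be a finite dimensional $F$-subspace with $\sigma W=uW$ for some $u\in L^*$. Then all ratios of nonzero elements of $W$ are bounded.
\end{Lemma}

\begin{proof}
Write a basis of $W$ as a column $w=(w_1,\ldots,w_r)^t$. Then $\sigma w=uAw$ with $A\in\GL_r(F)$, and $\sigma^nw$ is proportional to $A_nw$, where
$$
A_n=\sigma^{n-1}(A)\cdots\sigma(A)A.
$$
We apply $\nu_E$ and $h=h_{F/k}$ to a matrix by applying them to its set of entries. By (\ref{eq1}) and Lemma \ref{Heights}, it suffices to show that $h(A_n)$ is bounded. We may assume that $F\ne k$ and $r\ge2$.

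We first show that
\begin{equation}\label{eq3}
h(A_n)\le CD(n).
\end{equation}
Let $\tilde L$ be the fraction field of the tensor product over $F$ of $r+1$ copies of $L$, and let $w^{(0)},\ldots,w^{(r)}$ be the copies of $w$. The determinant of any $r$ of them is the antisymmetrization of $w_1\otimes\cdots\otimes w_r$, which is nonzero. So they form a projective frame, and $A_n$ is determined up to a scalar by the image of this frame. By Cramer's rule, the entries of $A_n$ are proportional to fixed polynomials over $\tilde L$ in the copies of the elements $\sigma^n(w_i/w_1)$. Now (\ref{eq3}) follows from (\ref{eq1}) and Lemma \ref{Heights}.

Let $Y$ be a model of $F/k$ on which $\sigma$ is an automorphism. For $E\in\cD(Y)$ and $P\in\GL_r(F)$, set
$$
\delta_E(P)=\nu_E(\det P)-r\nu_E(P)\ge0.
$$
This vanishes exactly on $F^*\GL_r(\cO_{Y,E})$. Thus $\delta_E(PQ)\le\delta_E(P)+\delta_E(Q)$, with equality if either term on the right is zero. Moreover,
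\begin{equation}\label{eq4}
r\,h(A_n)=\sum_E\delta_E(A_n)\deg E.
\end{equation}
Only the $\sigma$-orbits which meet the finite set $\Sigma=\{E\mid\delta_E(A)>0\}$ contribute to this sum. After replacing $\sigma$ by a power, each of these orbits is infinite or is a single point. We bound their contributions separately.

Write an infinite orbit as $E_i=\sigma^iE_0$, $i\in\ZZ$, where $E_i\in\Sigma$ only for $0\le i<s$. Since $\delta_{E_i}(\sigma^jA)=\delta_{E_{i-j}}(A)$, we have $\delta_{E_i}(A_n)=0$ for $i<0$ and for $i\ge n+s-1$, while
$$
\delta_{E_i}(A_n)=\delta_{E_{s-1}}(A_s)\quad\mbox{for }s-1\le i\le n-1.
$$
This common value is zero, by (\ref{eq3}), (\ref{eq4}) and slowness. Fewer than $2s$ indices $i\ge0$ remain. For these, $\delta_{E_i}(A_n)\le\sum_E\delta_E(A)$, and $\deg E_i$ is bounded by (\ref{eq2}), since $1$ is a bound for $\sigma$ on $F$. So the contribution of the orbit is bounded.

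Now suppose that $\sigma E=E$. Let $\pi$ be a uniformizer of $\cO_{Y,E}$, and let $\Lambda$ be the lattice of $r\times r$ matrices over $\cO_{Y,E}$. The semilinear map $\psi(P)=A^{-1}\sigma(P)A$ satisfies
$$
\psi^j\Lambda=A_j^{-1}\Lambda A_j\subset\pi^{-\delta_E(A_j)}\Lambda.
$$
Put $\Lambda_n=\Lambda+\psi\Lambda+\cdots+\psi^n\Lambda$. If every step of this chain were strict, we would have
$$
n\le\mbox{length}(\Lambda_n/\Lambda)\le r^2\max_{j\le n}\delta_E(A_j)\le CD(n)
$$
for all $n$, which is false. So some $\Lambda_n$ is mapped into itself by $\psi$, and there is $c$ with $A_j^{-1}\Lambda A_j\subset\pi^{-c}\Lambda$ for all $j$. Testing on the matrix units gives $\nu_E(A_j^{-1})+\nu_E(A_j)\ge-c$. As $\nu_E(\det A_j)\le-r\nu_E(A_j^{-1})$, we obtain $\delta_E(A_j)\le rc$.
\end{proof}

The systems $\sigma^jH^0(X,H)$ have different poles, so the degree of their sum can be much larger than the largest of their degrees. The next proposition rescales them so that their poles are shared. The construction of the set $\cU$ in its proof follows Cantat and de Cornulier \cite{CC} and Lonjou and Urech \cite{LU}.

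\begin{Proposition}\label{Poles}
Suppose that $\sigma$ is slow and that $F\ne L$ is a stable subfield. Suppose that $L/F$ is regular, and has a smooth model $Z_0$ with $H^1(Z_0,\cO_{Z_0})=0$. After replacing $\sigma$ by a power, there exist a model $Z$ of $L/F$, a very ample divisor $H$ and an effective Weil divisor $B$ on $Z$, and elements $u,\epsilon_0,\epsilon_1,\ldots$ of $L^*$ with the following property. If $V=H^0(Z,H)$ and $\phi(a)=u\sigma(a)$, then for all $j\ge0$,
$$
\sigma\epsilon_j\in F^*\epsilon_j\qquad\mbox{and}\qquad M_Z(\epsilon_j\phi^jV)\le H+CD(j)B.
$$
\end{Proposition}

\begin{proof}
Since $H^1(Z_0,\cO_{Z_0})=0$, the class group $\Cl(Z_0)$ is finitely generated, and its numerically trivial elements are torsion. If $p:Z\to Z_0$ is a morphism of models, then $\Cl(Z)$ is the direct sum of $p^*\Cl(Z_0)$ and the free group on the exceptional divisors. For any norm on $\Cl(Z)\otimes\RR$, we have
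\begin{equation}\label{eq5}
\|\Gamma\|\le C\deg\Gamma\quad\mbox{for all effective divisors $\Gamma$ on }Z.
\end{equation}
On $Z_0$ this holds because the degree is positive on nonzero pseudoeffective classes. On $Z$, it follows that the effective divisor $p^*p_*\Gamma$ has norm, and hence degree, at most $C\deg\Gamma$. The difference $\Gamma-p^*p_*\Gamma$ is then an exceptional divisor with coefficients $O(\deg\Gamma)$, which proves (\ref{eq5}).

Our first goal is to find a $\sigma$-invariant set which differs from $\cD_0=\cD(Z_0)$ in finitely many elements. Choose a nonzero rational form $\omega$ of top degree on $Z_0$, and a very ample divisor $H_0$ with $\dv(\omega)+H_0\ge0$. Let $V_0=H^0(Z_0,H_0)$. Locally on the smooth model $\sigma^nZ_0$, the form $\sigma^n\omega$ is a regular form times an element of $\sigma^nV_0$. So for $E\in\cD_0$,
$$
\mbox{ord}_E(\sigma^n\omega)\ge\nu_E(\sigma^nV_0).
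$$
The inequality is strict if $E\notin\sigma^n\cD_0$, because the Jacobian vanishes along a contracted divisor. Taking degrees, we get
$$
|\cD_0\setminus\sigma^n\cD_0|\le\deg K_{Z_0}+h(\sigma^nV_0)\le CD(n).
$$
Computing the rank of the class group of a model dominating both $Z_0$ and $\sigma^nZ_0$ shows that $|\sigma^n\cD_0\setminus\cD_0|=|\cD_0\setminus\sigma^n\cD_0|$.

As $\cD_0$ and $\sigma\cD_0$ differ in a finite set, only finitely many orbits meet both $\cD_0$ and its complement. On an infinite orbit, membership in $\cD_0$ is eventually constant in each direction. If it were different in the two directions, then $\cD_0$ and $\sigma^n\cD_0$ would differ in at least $n$ elements for all $n$, contradicting slowness. Let $\cU$ be the union of the orbits which meet $\cD_0$ and have only finitely many elements outside $\cD_0$. Then $\sigma\cU=\cU$, and $\cU$ differs from $\cD_0$ in a finite set. Choose a model $Z$ dominating $Z_0$ with $\cU\subset\cD(Z)$. Let $\cB$ be the finite set $\cD(Z)\setminus\cU$, and let $B$ be the sum of its elements.

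Consider the $\sigma$-equivariant divisor map
$$
\dv_{\cU}:L^*/F^*\longrightarrow\bigoplus_{E\in\cU}\ZZ E.
$$
Its kernel $G$ and cokernel $G'$ are the kernel and cokernel of $\ZZ^{\cB}\to\Cl(Z)$, so they are finitely generated. For $a\in G$, the coefficients of $\dv(\sigma^na)$ are at most $h(\sigma^na)$ in absolute value. For $E\in\cU$, we have $\|\sigma^nE\|\le CD(n)$ by (\ref{eq2}) and (\ref{eq5}). Thus $\|\sigma^n\|\le CD(n)$ on both groups. By Lemma \ref{Matrix}, we may replace $\sigma$ by a power which acts trivially on $G$ and $G'$.

Let $H$ be very ample on $Z$, and let $H_{\cU}$ be its part supported in $\cU$. There is $u\in L^*$ with $\sigma H_{\cU}=H_{\cU}+\dv_{\cU}(u)$. Since $M_Z(V)=H$, induction on $j$ gives
$$
M_Z(\phi^jV)=H+B_j\quad\mbox{with }B_j\in\ZZ^{\cB}.
$$
This divisor is linearly equivalent to an effective divisor of degree $h(\phi^jV)=h(\sigma^jV)$. By (\ref{eq2}) and (\ref{eq5}), the class of $B_j$ has norm at most $CD(j)$. The image of $\ZZ^{\cB}$ in $\Cl(Z)$ is a lattice up to finite torsion, so this class has a representative in $\ZZ^{\cB}$ with coefficients at most $CD(j)$. The representative is $B_j-\dv(\epsilon_j)$ for some $\epsilon_j$ whose class lies in $G$. These $\epsilon_j$ have the required properties.
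\end{proof}

\begin{Theorem}\label{Root}
Suppose that $X$ is a smooth projective variety of dimension $d$ with $H^1(X,\cO_X)=0$, and that $f$ is a birational self-map of $X$. If $D_f$ is unbounded, then there is $c>0$ such that $D_f(n)\ge cn^{1/d}$ for all $n$.
\end{Theorem}

\begin{proof}
Suppose that there is no such $c$. Then $\sigma=f^*$ has a bound $D$ on $L=k(X)$ with $\liminf D(n)^d/n=0$. Apply Proposition \ref{Poles} to $L/k$, and let $F$ be the field of bounded elements. The $\epsilon_j$ lie in $F$, since $\sigma\epsilon_j\in k^*\epsilon_j$.

Let $W_n$ be the $F$-span of $V,\phi V,\ldots,\phi^nV$. Choose an ample Cartier divisor $A$ on $Z$ with $A\ge H$ and $A\ge B$. Then $W_n$ is spanned by elements of $H^0(Z,tA)$ for an integer $t\le CD(n)$, and the Hilbert function of $A$ gives
$$
\dim_FW_n\le CD(n)^d.
$$
So the chain $W_0\subset W_1\subset\cdots$ has a step $W_n=W_{n+1}$, and then $\phi W_n=W_n$.

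In characteristic zero, $L/F$ is regular. In characteristic $p$, we replace $F$ by $F^{1/q}$, $L$ by $LF^{1/q}$ and $W_n$ by its span, where $q$ is a large power of $p$. This makes the extension regular. The automorphism $\sigma$ extends uniquely, it is still slow, and the elements of $F^{1/q}$ are bounded. By Lemma \ref{Linear}, the ratios of elements of $V$ are bounded. They generate $k(X)$, so $D_f$ is bounded.
\end{proof}

\section{A sharper count}\label{Sharper}

In this section the characteristic is zero, and $L/F$ is a regular extension of transcendence degree $e\ge1$. We assume that the canonical divisor of one, and hence every, smooth model is not pseudoeffective. Let $\Omega=\bigwedge^e\Omega_{L/F}$. By a {\it system} we mean a finite dimensional $F$-subspace $W\subset L$ whose ratios generate $L$ over $F$.

Given a system $W$, choose a smooth model $Z$ on which it has no base points. Then $M=M_Z(W)$ is big and base point free. For positive integers $a,b$, the subspace $H^0(Z,aK_Z+bM)$ of $\Omega^{\otimes a}$ does not depend on $Z$. Hence neither does the positive real number
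$$
\mu(W)=\max\{t\mid M+tK_Z\mbox{ is pseudoeffective}\}.
$$

By Theorem 1.1 of \cite{B2}, the Fano varieties of dimension at most $e$ over $\overline F$ with $\frac12$-log canonical singularities form a bounded family. Consequently (see Lemma 2.24 of \cite{B1} for the Cartier index), we can fix positive integers $m$ and $v$ such that for each such variety $G$,
\begin{equation}\label{eq6}
-mK_G\mbox{ is a very ample Cartier divisor of degree at most }v.
\end{equation}
The next lemma is a variant of known applications of this boundedness to pseudoeffective thresholds; see Di Cerbo \cite{DC}, Han and Li \cite{HL}, and Lehmann, Tanimoto and Tschinkel \cite{LTT}.

\begin{Lemma}\label{Fano}
Let $W$, $Z$ and $M$ be as above, and let $\mu=\mu(W)$.
\begin{enumerate}
\item[1.] The number $v!\,\mu$ is an integer, and the Iitaka dimension $\kappa$ of $M+\mu K_Z$ satisfies $0\le\kappa<e$.
\item[2.] Suppose that $\kappa=0$, and let $N$ be the unique effective $\QQ$-divisor with $N\sim_{\QQ}M+\mu K_Z$. Then
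$$
2\le\dim_FH^0(Z\setminus\mbox{\rm Supp}\,N,-mK_Z)\le v+e.
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
We may extend scalars to $\overline F$. Let $\Delta$ be $1/(l\mu)$ times a general member of $|lM|$, with $l$ large. Then $(Z,\Delta)$ is $\frac12$-log canonical, $\Delta$ is big, and $K_Z+\Delta$ is pseudoeffective but not big. By Theorem 1.2 and Corollary 3.9.2 of \cite{BCHM}, the pair has a log terminal model $(Z',\Delta')$, and $K_{Z'}+\Delta'$ is semiample. Let $Z'\to T$ be the contraction which it defines. Then $\dim T<e$.

Let $G_0$ be a general fiber, of dimension $r\ge1$, and let $\Delta_0=\Delta'|_{G_0}$. The pair $(G_0,\Delta_0)$ is $\frac12$-log canonical, and
$$
-K_{G_0}\sim_{\RR}\Delta_0\sim_{\RR}\mu^{-1}M_0,
$$
where $M_0$ is the big integral Weil divisor induced by $M$. For small $\eta>0$, the pair $(G_0,(1+\eta)\Delta_0)$ is Kawamata log terminal, and its log canonical divisor is $\RR$-linearly equivalent to the big divisor $-\eta K_{G_0}$. By Theorem 1.2 of \cite{BCHM} it has a log canonical model $G_0\dashrightarrow G$. This birational contraction is the ample model of $-K_{G_0}$. It preserves the discrepancies of $(G_0,\Delta_0)$, because $K_{G_0}+\Delta_0\sim_{\RR}0$. Thus $G$ is a $\frac12$-log canonical Fano variety.

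The image $M_G$ of $M_0$ is an integral Weil divisor with $M_G\sim_{\RR}-\mu K_G$. So
$$
\mu\cdot(-mK_G)^r=m\,(M_G\cdot(-mK_G)^{r-1})\in\ZZ,
$$
and $v!\,\mu\in\ZZ$ by (\ref{eq6}). Since $\kappa=\dim T$, this proves 1.

If $\kappa=0$, then $G_0=Z'$ and $K_{Z'}+\Delta'\sim_{\QQ}0$. The map $Z\dashrightarrow Z'$ is $(K_Z+\Delta)$-negative, so the divisors which it contracts are exactly the components of $N$. Hence
$$
H^0(Z\setminus\mbox{Supp}\,N,-mK_Z)=H^0(G_0,-mK_{G_0})=H^0(G,-mK_G).
$$
By (\ref{eq6}), the last space has dimension between $e+1$ and $v+e$.
\end{proof}

We write $\kappa(W)$ for $\kappa$. Consider the field generated over $F$ by the ratios of elements of the spaces $H^0(Z,aK_Z+bM)$ with $a/b=\mu(W)$, and let $I(W)$ be its algebraic closure in $L$. It has transcendence degree $\kappa(W)$ over $F$. Define
$$
\Theta(W)=H^0(Z\setminus\mbox{Supp}\,N,-mK_Z)\subset\Omega^{\otimes(-m)}
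$$
if $\kappa(W)=0$, and $\Theta(W)=0$ otherwise. This space does not depend on $Z$. Indeed, on a higher smooth model $p:Z_1\to Z$, the divisor $N$ is replaced by $p^*N+\mu K_{Z_1/Z}$, which contains every exceptional divisor. So the set of prime divisors outside the support is unchanged.

The {\it value} of $W$ is the triple
$$
\iota(W)=(\mu(W),\ \kappa(W),\ \dim_F\Theta(W)),
$$
and values are ordered lexicographically. The use of such a triple is suggested by the Sarkisov degree \cite{C}. Multiplying $W$ by an element of $L^*$ does not change $\iota(W)$, $I(W)$ or $\Theta(W)$. If $\sigma F=F$, then by transport of structure,
\begin{equation}\label{eq7}
\iota(\sigma W)=\iota(W),\qquad I(\sigma W)=\sigma I(W),\qquad\Theta(\sigma W)=\sigma\Theta(W).
\end{equation}

\begin{Proposition}\label{Count}
The values of systems have the following properties.
\begin{enumerate}
\item[1.] There is a constant $C$ such that for all $t\ge1$, the systems with $h(W)\le t$ have at most $Ct$ distinct values.
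\item[2.] If $W\subset W'$, then $\iota(W)\le\iota(W')$. If equality holds, then $I(W)=I(W')$ and $\Theta(W)=\Theta(W')$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix a smooth model $Z_0$. There is a linear form $\gamma$ on $N^1(Z_0)_{\RR}$ which is nonnegative on pseudoeffective classes and has $\gamma(K_{Z_0})=-1$. Pushing forward from a higher model shows that $M_{Z_0}(W)+\mu(W)K_{Z_0}$ is pseudoeffective. Since the degree bounds the norm of a pseudoeffective class,
$$
\mu(W)\le\gamma(M_{Z_0}(W))\le Ch(W).
$$
Now 1 follows from Lemma \ref{Fano}.

For 2, use one model $Z$ for both systems. Then $M'=M_Z(W')\ge M$, so $\mu(W')\ge\mu(W)$. If these are equal, then the inclusions $H^0(Z,aK_Z+bM)\subset H^0(Z,aK_Z+bM')$ give $I(W)\subset I(W')$, and so $\kappa(W)\le\kappa(W')$. If these are also equal, then $I(W)=I(W')$, as both fields are algebraically closed in $L$. If the common Iitaka dimension is positive, both spaces $\Theta$ are zero. If it is zero, then $N'=N+M'-M\ge N$, and so $\Theta(W)\subset\Theta(W')$.
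\end{proof}

\begin{Corollary}\label{Repeat}
Suppose that $\sigma F=F$, that $\phi=u\sigma$ with $u\in L^*$, and that $V$ is a system. Let $W_n=V+\phi V+\cdots+\phi^nV$, and assume that $\liminf h(W_n)/n=0$. Then one of the following holds.
\begin{enumerate}
\item[1.] There is a stable field between $F$ and $L$ whose transcendence degree over $F$ is strictly between $0$ and $e$.
\item[2.] There is an $F$-subspace $W\subset L$ with $2\le\dim_FW<\infty$ and $\sigma W=u'W$ for some $u'\in L^*$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The values $\iota(W_n)$ are nondecreasing. If they were all distinct, then 1 of Proposition \ref{Count} would give $n\le Ch(W_n)$ for all $n$. So $\iota(W_n)=\iota(W_{n+1})$ for some $n$. Both $W_n$ and $\phi W_n$ are contained in $W_{n+1}$, and by (\ref{eq7}) all three have the same value. By 2 of Proposition \ref{Count},
$$
I(W_n)=I(W_{n+1})=\sigma I(W_n),\qquad\Theta(W_n)=\Theta(W_{n+1})=\sigma\Theta(W_n).
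$$
If $\kappa(W_n)>0$, then $I(W_n)$ is a field as in 1. Otherwise, choose a generator $\xi$ of the one dimensional $L$-vector space $\Omega^{\otimes(-m)}$, and write $\Theta(W_n)=W\xi$. Then 2 holds with $u'=\xi/\sigma\xi$.
\end{proof}

\section{The rate of growth of degree sequences}\label{Growth}

The characteristic is zero in this section. It remains to treat the extensions which were excluded in Section \ref{Sharper}. For these we use the familiar principle that minimal models are unique in codimension one.

\begin{Lemma}\label{Psef}
Suppose that $\sigma$ is slow, and that $F\ne L$ is a stable field of bounded elements with $L/F$ regular. If a smooth model of $L/F$ has pseudoeffective canonical divisor, then all elements of $L$ are bounded.
\end{Lemma}

\begin{proof}
Let $Y$ be a model of $F/k$ on which $\sigma$ is an automorphism (a point if $F=k$). Let $X$ be a smooth model of $L/k$ which maps to $Y$, and let $A$ be a big and semiample divisor on $X$. For rational $\eta>0$, the divisor $K_X+\eta A$ is big over $Y$. For $E\in\cD(X)$, let $o_E(\eta)$ be the infimum of the coefficients of $E$ in the effective $\QQ$-divisors which are $\QQ$-linearly equivalent over $Y$ to $K_X+\eta A$. It does not decrease as $\eta$ decreases. Put
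$$
\cU=\{E\in\cD(X)\mid\lim_{\eta\to0}o_E(\eta)=0\}.
$$
The limit is independent of $A$, since for a second choice $A'$, the divisors $cA-A'$ and $cA'-A$ are equivalent to effective divisors for large $c$. If $p:X_1\to X$ is a higher smooth model, then the effective divisors equivalent over $Y$ to $K_{X_1}+\eta p^*A$ are the divisors $p^*\Gamma+K_{X_1/X}$, where $\Gamma$ is effective and equivalent over $Y$ to $K_X+\eta A$. Thus $\cU$ is independent of $X$, and so $\sigma\cU=\cU$.

Take $A$ to be ample. By Theorem 1.2 and Corollary 3.9.2 of \cite{BCHM}, $K_X+\eta A$ has a $\QQ$-factorial log terminal model $X_\eta$, projective over $Y$, on which it becomes semiample over $Y$. The divisors contracted by $X\dashrightarrow X_\eta$ are therefore those with $o_E(\eta)>0$. Their number is at most the Picard number of $X$, so the set of them is constant for small $\eta$. For such $\eta$ we have $\cD(X_\eta)=\cU$.

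Thus $\sigma$ is an isomorphism in codimension one of the $\QQ$-factorial projective variety $X_\eta$. It acts linearly on $N^1(X_\eta)_{\RR}$, preserving the lattice of classes of integral Weil divisors. The degree bounds the norm of an effective class, so $\|\sigma^n\|\le CD(n)$ by (\ref{eq2}). By Lemma \ref{Matrix} the action has finite order. For $a\in L^*$, the polar divisor of $\sigma^na$ is the image under $\sigma^n$ of the polar divisor of $a$, so its degree is bounded.
\end{proof}

\begin{Theorem}\label{Main}
Suppose that $X$ is a normal projective variety over an algebraically closed field of characteristic zero, and that $f$ is a dominant rational self-map of $X$. Then either the degrees $\deg(f^n)$ are bounded, or there is $c>0$ such that
$$
\max_{0\le j\le n}\deg(f^j)\ge cn
$$
for all $n\in\NN$.
\end{Theorem}

\begin{proof}
If $f$ has topological degree $\delta>1$, then $\deg(f^n)\ge\delta^{n/d}(H^d)$ by the Khovanskii--Teissier inequality. So we may assume that $f$ is birational. Suppose that there is no $c$ as in the statement. Then $\sigma=f^*$ is slow on $L=k(X)$. Let $F$ be the field of bounded elements. We assume that $F\ne L$ and derive a contradiction.

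Among the subfields of $L$ which properly contain $F$ and are stable under a positive power of $\sigma$, choose one of least transcendence degree $e$ over $F$. Replace $L$ by this field and $\sigma$ by this power. Since $F$ is algebraically closed in $L$, the extension $L/F$ is regular and $e\ge1$. By our choice,
\begin{equation}\label{eq8}
\begin{array}{l}
\mbox{an intermediate field of $L/F$ which is stable under a positive}\\
\mbox{power of $\sigma$ has transcendence degree $0$ or $e$ over $F$.}
\end{array}
\end{equation}

Let $Z_0$ be a smooth model of $L/F$. By Lemma \ref{Psef}, $K_{Z_0}$ is not pseudoeffective. The function field of the image of $Z_0$ in its Albanese torsor is independent of the smooth model, so it is stable. By (\ref{eq8}), the Albanese map is constant or generically finite. In the second case $Z_0$ would carry a nonzero regular $e$-form, which is impossible. Hence $H^1(Z_0,\cO_{Z_0})=0$.

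Now apply Proposition \ref{Poles} to $L/F$. Each space $F+F\epsilon_j$ is preserved by $\sigma$, so $\epsilon_j$ is bounded by Lemma \ref{Linear}. That is, $\epsilon_j\in F^*$. The systems $W_n=V+\phi V+\cdots+\phi^nV$ therefore satisfy
$$
M_Z(W_n)\le H+CD(n)B,\qquad\mbox{so that}\qquad h_{L/F}(W_n)\le CD(n).
$$
Thus Corollary \ref{Repeat} applies. Its first alternative is excluded by (\ref{eq8}). In the second, the ratios of elements of $W$ are bounded by Lemma \ref{Linear}, and so lie in $F$. This contradicts $\dim_FW\ge2$.
\end{proof}

\begin{Corollary}\label{Gap}
In characteristic zero, if $\deg(f^n)=o(n)$, then $\deg(f^n)$ is bounded. In particular, $\limsup\log\deg(f^n)/\log n$ never lies in the interval $(0,1)$.
\end{Corollary}

\begin{Example}\label{Ex} (Linear rate of growth)

Each of the maps
$$
(x,y)\mapsto(x,xy),\qquad(x,y)\mapsto\Big(x+1,y+\frac1x\Big),\qquad(x,y,z)\mapsto(x,z,xz-y)
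$$
satisfies $\deg(f^n)=n+1$.
\end{Example}

\begin{proof}
The $n$-th iterates of the first two maps are $(x,x^ny)$ and $(x+n,y+Q'/Q)$, where $Q=x(x+1)\cdots(x+n-1)$. That of the third is $(x,z_{n-1},z_n)$, where $z_{-1}=y$, $z_0=z$ and $z_{n+1}=xz_n-z_{n-1}$. The leading term of $z_n$ is $x^nz$.
\end{proof}

Adding variables which are fixed by $f$, we see that the rate in Theorem \ref{Main} is attained in every dimension $d\ge2$, and by polynomial automorphisms when $d\ge3$.

\section{Must every large iterate have large degree?}\label{When}

Suppose that the characteristic is zero and that $D_f$ is unbounded. Theorem \ref{Main} gives $\deg(f^n)\ge cn$ at each of the infinitely many $n$ where the degree reaches a new maximum. Cantat and Xie show that $\deg(f^n)$ tends to infinity (Theorem B of \cite{CX}). It is natural to expect that $\deg(f^n)\ge cn$ for every $n$. Our argument does not show this, since the estimate for $h(W_n)$ uses all of the iterates up to the $n$-th.

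We have also not proven Theorem \ref{Main} in positive characteristic, where we obtain only Theorem \ref{Root}. The construction of the chain in Section \ref{Bound} needs no assumption on the characteristic. The sharper count of its steps uses resolution of singularities, the minimal model program and the boundedness of Fano varieties.

\end{document}
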